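\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\lt}{\mathscr{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The square-root rate of mixing]{The square-root rate of mixing for circle extensions of linear Anosov maps}
\author{Claude}
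\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a hyperbolic automorphism of $\T$ with expanding eigenvalue $\lambda$. We consider its circle extension by any trigonometric polynomial not cohomologous to a constant, or more generally by any function in an explicit open and dense subset of $C^\infty(\T)$. We prove that only finitely many Ruelle resonances lie outside any disc of radius larger than $\lambda^{-1/2}$, and that correlations have a finite expansion down to this rate. The number $\lambda^{-1/2}=e^{\frac12P(-2\log J^u)}$ is the rate proposed by Naud, and for generic extensions the decay estimate is sharp. The main step is the optimal $L^2$ bound for an oscillatory integral operator whose phase is the temporal distance function.
\end{abstract}

\maketitle

\section{Introduction}
Let $A\in SL_2(\Z)$ have eigenvalues $\lambda>1>\lambda^{-1}$, and let it act on $\T=\R^2/\Z^2$. The square of any hyperbolic automorphism is of this kind. A smooth function $\tau:\T\to\R$ defines the circle extension
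$$\widehat A_\tau(x,\omega)=(Ax,\omega+\tau(x)),$$
a partially hyperbolic diffeomorphism of $\T\times\R/\Z$ which preserves volume. Expanding observables in the modes $e^{2\pi iq\omega}$ gives
\begin{equation}\label{modes}
C_{\varphi,\psi}(n):=\int(\varphi\circ\widehat A_\tau^{\,n})\,\psi=\sum_{q\in\Z}\int_{\T}(\lt_q^n\varphi_q)\,\psi_{-q},\qquad \lt_qf:=e^{2\pi iq\tau}f\circ A.
\end{equation}
Each $\lt_q$ has a discrete set of {\it Ruelle resonances} (see \S\ref{deduce}). The difficulty is to understand what happens as $q\to\infty$.

Dolgopyat \cite{Do} proved that generic extensions mix faster than any polynomial. For the closely related Anosov flows in dimension three, exponential mixing is due to Tsujii \cite{Ts18} in the generic volume preserving case, and to Tsujii and Zhang \cite{TZ} for all smooth mixing flows; see also \cite{TZ26}. These proofs give a small, unspecified exponent. Naud \cite{Naud} asked what the true rate is for very regular observables. He obtained lower bounds in terms of topological pressure and proposed $e^{\frac12P(-2\log J^u)}$ as the optimal one. The same value is conjectured for the generic asymptotic spectral gap by Faure and Weich \cite{FW}. For a linear map it equals $\lambda^{-1/2}$, which expresses square-root cancellation among $\lambda^n$ orbit segments.

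Upper bounds of this strength are known in two situations. The first is that of a smooth invariant contact form: see Tsujii \cite{Ts10} for flows, and Faure and Tsujii \cite{FT} for prequantum circle bundles, which are never trivial. The second is that of an expanding base, where the bound holds for a residual set of $\tau$ by work of Tsujii \cite{Ts08}, Faure \cite{Fa} and Nakano, Tsujii and Wittsten \cite{NTW}. Neither applies to $\widehat A_\tau$, whose strong stable and strong unstable bundles both fail to be $C^1$.

To state our result, let $\rho_\infty(\tau)$ be the infimum of those $\rho>0$ for which there is an integer $k\ge1$ with
\begin{equation}\label{rhodef}
\Big|\int_{\T}(\lt_q^nf)\,g\Big|\le q^k\rho^n\|f\|_{C^k}\|g\|_{C^k}\qquad\text{for all } q\ge k,\ n\ge0,\ f,g\in C^\infty(\T).
\end{equation}
This is the rate of mixing once finitely many modes are set aside. We write $\tau^{(n)}=\sum_{j=0}^{n-1}\tau\circ A^j$.

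\begin{theorem}\label{main}
There is an open and dense set $\U\subset C^\infty(\T,\R)$, containing {\bf every} trigonometric polynomial which is not cohomologous to a constant, such that the following holds for all $\tau\in\U$ and $\rho>\lambda^{-1/2}$.
\begin{itemize}
\item There are $q_0$ and $C$ such that for all $|q|\ge q_0$ and $n\ge0$,
$$\Big|\int_{\T}(\lt_q^nf)\,g\Big|\le C|q|\,\rho^n\|f\|_{C^2}\|g\|_{C^2}.$$
\item The operators $\lt_q$, $q\in\Z$, have altogether finitely many resonances $z_1,\dots,z_J$ of modulus at least $\rho$. The map $\widehat A_\tau$ is exponentially mixing, and for smooth $\varphi,\psi$ there are polynomials $p_j$ with
$$C_{\varphi,\psi}(n)=\sum_{j=1}^Jp_j(n)z_j^n+O(\rho^n).$$
\item For $|q|\ge q_0$ we have $\sum_{A^nx=x}e^{2\pi iq\tau^{(n)}(x)}=O_q\big((\lambda\rho)^n\big)$.
\end{itemize}
Moreover $\rho_\infty(\tau)=\lambda^{-1/2}$ for all $\tau$ in a residual subset of $\U$.
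\end{theorem}

The set $\U$ is defined in \S\ref{flat} by an explicit condition which does not depend on $\rho$, and the upper bounds involve no randomization of $\tau$. They also give, for suspension flows over $A$ with roof in $\U$, the high frequency spectral gap known in the contact case (\S\ref{deduce}). We do not prove Naud's lower bound for every individual $\tau$, and we do not treat nonlinear $A$.

\bigskip\noindent{\bf An example.} Take $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\tau(x)=\cos2\pi x_1$. This function has mean zero and equals $1$ at a fixed point, so it is not cohomologous to a constant. Hence the map
$$(x_1,x_2,\omega)\mapsto(2x_1+x_2,\ x_1+x_2,\ \omega+\cos2\pi x_1)$$
has only finitely many resonances outside any disc of radius larger than $\frac{\sqrt5-1}2=0.618\ldots$, the constant computed in \cite{Naud}.

\bigskip
Here is the plan. In \S\ref{red} we reduce the upper bounds to an $L^2$ estimate for an oscillatory integral operator, and in \S\ref{flat} we study $\U$. The estimate is proved by contradiction. On a small rectangle the phase is $c\,us$ plus a rough term, where $c$ is a Birkhoff sum. In \S\ref{fact} we factor the operator through smaller rectangles and single out sets on which it behaves as badly as possible. A tiny change of $c$ inserts a diagonal unitary between the two factors, and in \S\ref{twist} we show that the worst behaviour survives very few such changes. In \S\ref{entropy} we show that $c$ nevertheless takes many values on the worst sets. The lower bound is proved in \S\ref{lower}.

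Several tools come from elsewhere. The factorization is the butterfly scheme of numerical analysis \cite{CDY}; compare the submultiplicativity argument of Dyatlov and Jin \cite{DJ}. The quantity $c$ is a version of the approximate non-integrability of \cite{Ts18}. We use Shmerkin's inverse theorem \cite{Sh}, and the strategy of contradicting an extremal exponent follows Hochman \cite{Ho} and \cite{Sh}. Khalil \cite{Kh} applied such inverse theorems to exponential mixing, and Cohen and Dyatlov \cite{CD} exploit nonlinearity of the phase in a related uncertainty principle.

\section{Reduction to an oscillatory integral}\label{red}
\subsection{The temporal distance}
We use area preserving linear coordinates in which $A(u,s)=(\lambda u,\lambda^{-1}s)$. Then $\Z^2$ becomes a lattice $\Gamma$. For $w=(w^u,w^s)\in\Gamma$, the product $w^uw^s$ is proportional to the integer $\det(w,Aw)$, so
\begin{equation}\label{norm}
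|w^uw^s|\ge c_0>0\qquad\text{if } w\ne0.
\end{equation}
Write $\tau=\sum\widehat\tau(\xi,\eta)e^{i(\xi u+\eta s)}$, with $(\xi,\eta)$ in the dual lattice, and set
\begin{equation}\label{box}
\Box(u,u';s,s')=\sum_{j\in\Z}\sum_{\xi,\eta}\widehat\tau(\xi,\eta)\big(e^{i\lambda^j\xi u}-e^{i\lambda^j\xi u'}\big)\big(e^{i\lambda^{-j}\eta s}-e^{i\lambda^{-j}\eta s'}\big).
\end{equation}
The {\it temporal distance} is $\Delta(u,s)=\Box(u,0;s,0)$. Thus
$$\Box(u,u';s,s')=\Delta(u,s)-\Delta(u',s)-\Delta(u,s')+\Delta(u',s').$$
The upper bounds in Theorem \ref{main} come from the following statement.

\begin{theorem}\label{osc}
Let $\tau\in\U$, $\epsilon>0$, and let $I,J$ be bounded intervals. The operator $L^2(J)\to L^2(I)$ with kernel $e^{it\Delta(u,s)}$ has norm $O(t^{-1/2+\epsilon})$ as $t\to+\infty$.
\end{theorem}

Errors in phases will be measured in the projective tensor norm. For a function $\Psi$ of $k$ variables, let $\|\Psi\|_V$ be the infimum of $\sum_i\prod_l\|f_{i,l}\|_\infty$ over all representations $\Psi=\sum_if_{i,1}\otimes\dots\otimes f_{i,k}$, where integrals over $i$ are also allowed. This is an algebra norm. Multiplying the kernel of an operator by $\Psi(u,s)$ increases its operator norm, and each Schatten norm $\|\cdot\|_p$, by a factor at most $\|\Psi\|_V$. So these norms change by bounded factors when we add to a real phase a function of $u$, a function of $s$, and a function of bounded $V$-norm.

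Suppose that $u'$ is a function of $u$ and $s'$ is a function of $s$, with $|u-u'|\le\delta$, $|s-s'|\le\delta'$ and $\delta\delta'\le\frac12$. The $j$-th term of \eqref{box} has $V$-norm at most $C\min(1,\lambda^j\delta)\min(1,\lambda^{-j}\delta')$. Hence
\begin{equation}\label{crude}
\|\Box(u,u';s,s')\|_V\le C\delta\delta'|\log\delta\delta'|.
\end{equation}

\subsection{From the operator bound to long orbits}
\begin{prop}\label{long}
Let $\tau\in\U$, $0<\epsilon<\frac12$ and $\sigma_0>0$. For $|t|$ large enough, $|\sigma|\le\sigma_0$ and all $n\ge0$,
$$\Big|\int_{\T}e^{(\sigma+it)\tau^{(n)}}(f\circ A^n)\,g\Big|\le C|t|\,\lambda^{-(\frac12-\epsilon)n}\,\|e^{\sigma\tau^{(n)}}\|_\infty\|f\|_{C^2}\|g\|_{C^2}.$$
\end{prop}
\begin{proof}
Functions of class $C^2$ have absolutely convergent Fourier series, so we may replace $(f\circ A^n)g$ by an arbitrary character. Call the resulting integrand $\Phi$. We may assume $t>0$. Let $N$ be the least positive integer with $tN\le\lambda^N$, so that $\lambda^N=t^{1+o(1)}$, and let $K=\lceil n/N\rceil$. The claim is trivial for $K\le2$.

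Choose $\chi\in C_c^\infty(\R^2)$ whose translates by $\Gamma$ sum to $1$. With $z_k=(u_k,s_k)=A^Nz_{k-1}-w_k$,
$$\int_{\T}\Phi=\sum_{w_1,\dots,w_K\in\Gamma}\int_{\R^2}\Phi(z_0)\prod_{k=0}^K\chi(z_k)\,dz_0.$$
Only vectors in $\Gamma_N=\{w\in\Gamma:|w^u|\le C\lambda^N,\ |w^s|\le C\}$ contribute. Use $(u_K,s_0)$ as integration variables. They range over a bounded set, $dz_0=\lambda^{-KN}du_Kds_0$, and $z_0=h_0+\dots+h_{K+1}$ with
$$h_0=(0,s_0),\qquad h_k=(\lambda^{-kN}w_k^u,0)\quad(1\le k\le K),\qquad h_{K+1}=(\lambda^{-KN}u_K,0).$$
For $0\le k<l\le K+1$ we have $\dist(A^jh_k,\Gamma)\le C\lambda^{kN-j}$ and $|A^jh_l|\le C\lambda^{j-(l-1)N}$.

Fix $s_0,u_K,w_K$, and take $V$-norms in the variables $w_1,\dots,w_{K-1}$. The character and the cutoffs have bounded norms, by Fourier inversion. Apply the identity
$$\prod_k\zeta_k=1+\sum_k(\zeta_k-1)+\sum_{k<l}(\zeta_k-1)\zeta_{k+1}\cdots\zeta_{l-1}(\zeta_l-1)$$
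to the values $\zeta_k$ of each Fourier mode of $\tau$ at $A^jh_k$, and sum over the modes and over $0\le j<n$. This writes $\tau^{(n)}(z_0)$ as a sum of functions of one variable, plus $\sum_{k<l}\phi_{k,l}$, where
$$\|\phi_{k,l}\|_V\le C\sum_j\min(1,\lambda^{kN-j})\min(1,\lambda^{j-(l-1)N})\le C\big(1+(l-k-1)N\big)\lambda^{-(l-k-1)N}.$$
The terms with $l\ge k+2$ therefore have total norm $O(K/t)$. For $1\le k\le K-2$, extending the sum over $j$ to $\Z$ changes $\phi_{k,k+1}$ by $O(\lambda^{-N})$ and turns it into $\Delta(\lambda^{-N}w_{k+1}^u,-w_k^s)$. The remaining three terms depend on at most one variable. So
$$\Phi(z_0)\prod_k\chi(z_k)=\Psi\prod_{k=1}^{K-2}e^{it\Delta(\lambda^{-N}w^u_{k+1},-w^s_k)},\qquad\|\Psi\|_V\le C^K\|e^{\sigma\tau^{(n)}}\|_\infty.$$

By \eqref{norm}, the points $\lambda^{-N}w^u$, $w\in\Gamma_N$, are $c\lambda^{-N}$-separated, and so are the points $-w^s$. In particular $\#\Gamma_N\le C\lambda^N$. It follows that
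$$\Big|\int\Phi\Big|\le C^K\|e^{\sigma\tau^{(n)}}\|_\infty\|\mathcal M\|^{K-2},\qquad \mathcal M=\big(\lambda^{-N}e^{it\Delta(\lambda^{-N}v^u,-w^s)}\big)_{v,w\in\Gamma_N}.$$
Attach disjoint intervals of length $c\lambda^{-N}$ to these points. Replacing $u$ and $s$ by the corresponding points changes $t\Delta$ by $O(tN\lambda^{-N})=O(1)$ in $V$-norm, by \eqref{crude}. Theorem \ref{osc} thus gives $\|\mathcal M\|\le t^{-1/2+o(1)}$. For large $t$ we obtain $C^K\|\mathcal M\|^{K-2}\le C^2\lambda^{-(\frac12-\epsilon)N(K-2)}\le C^2t\lambda^{-(\frac12-\epsilon)n}$.
\end{proof}

\subsection{The upper bounds in Theorem \ref{main}}\label{deduce}
The first item is Proposition \ref{long} with $t=2\pi q$ and $\sigma=0$. For the others we recall the following from Baladi and Tsujii \cite{BT1,BT2}. For each $q$ and $r>0$ there is a Banach space of distributions, containing $C^\infty(\T)$ densely, on which $\lt_q$ has essential spectral radius less than $r$. Its eigenvalues of modulus larger than $r$ do not depend on the space and are called resonances. Their inverses are the zeros of the entire function
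$$\exp\Big(-\sum_{n\ge1}\frac{z^n}n\sum_{A^nx=x}\frac{e^{2\pi iq\tau^{(n)}(x)}}{|\det(I-A^n)|}\Big).$$

By density, the inverse of each resonance is a pole of $\sum_nz^n\int(\lt_q^nf)g$ for some smooth $f,g$. The first item, used with a slightly smaller $\rho$, shows that $\lt_q$ has no resonance of modulus at least $\rho$ when $|q|$ is large. Cauchy's estimates for the logarithm of the determinant give the third item. The expansion of $C_{\varphi,\psi}$ follows from \eqref{modes}, using the spectral decomposition for $|q|<q_0$ and the first item for $|q|\ge q_0$.

Since $A$ mixes exponentially, it remains to exclude resonances of modulus at least $1$ for $q\ne0$. As $\lt_q$ is unitary on $L^2$, the corresponding pole would lie on the unit circle, and by the spectral theorem $\lt_q$ would have an $L^2$ eigenfunction. Its modulus is constant by ergodicity of $A$. Its powers are then eigenfunctions of all $\lt_{kq}$, which contradicts the first item. \qed

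\medskip
Suppose also that $\tau>0$, and consider the suspension flow with roof $\tau$. Its least unstable Lyapunov exponent is $\chi_{\min}=\log\lambda/\lim_n\frac1n\max\tau^{(n)}$. Up to an entire function, the Laplace transform of a correlation function of smooth observables is
$$\sum_{n\ge1}\int_{\T}e^{-z\tau^{(n)}}(\varphi_z\circ A^n)\,\psi_{-z},\qquad\varphi_z(x)=\int_0^{\tau(x)}e^{-zh}\varphi(x,h)\,dh.$$
By Proposition \ref{long}, it is holomorphic for $\mathrm{Re}\,z>-\chi_{\min}/2+\epsilon$ and $|\mathrm{Im}\,z|>t_0(\epsilon)$. This is the gap obtained for contact flows in \cite{Ts10}.

\section{The set $\U$}\label{flat}
Put $b=\partial_u\partial_s\tau$. For $z\in\T$, $v\in[1,\lambda]$, $j\ge0$, and $\phi\in C^2[0,1]$ vanishing at $0$ and $1$, set
$$\mathcal K_j(\phi;z,v)=\sum_{i\in\Z}\lambda^i\int_0^1(\partial_u^{j+1}\partial_s^jb)\big(A^i(z+(rv,0))\big)\phi(r)\,dr.$$
The $i$-th term is $O(\lambda^{-|i|}\|\phi\|_{C^2})$, after two integrations by parts when $i>0$. We define $\U$ as the set of $\tau$ such that, for every $(z,v)$, there are $k,l\ge1$ with
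\begin{equation}\label{nonflat}
\mathcal K_{k+l}\big(r^l(1-r)^k;z,v\big)\ne0.
\end{equation}
By compactness, each $\tau\in\U$ has an integer $L$ such that one can always take $k+l<L$. It follows that $\U$ is open. It is dense by the next lemma.

\begin{lemma}
A trigonometric polynomial which is not in $\U$ is cohomologous to a constant.
\end{lemma}
\begin{proof}
Fix $(z,v)$ at which \eqref{nonflat} fails for all $k,l$. Decompose $\tau-\int\tau$ into eigenfunctions of $\partial_u\partial_s$ with distinct eigenvalues $Q$. These are nonzero. Then $\mathcal K_j=\sum_QQ^j\mathcal K^Q$, where $\mathcal K^Q$ is the functional $\mathcal K_0$ of the corresponding component. The functions $r^l(1-r)^k$ with $k+l=j$ span the polynomials of degree at most $j$ which vanish at $0$ and $1$. So any polynomial $\phi$ vanishing at $0$ and $1$ has $\mathcal K_j(\phi)=0$ for all large $j$. By Vandermonde, $\mathcal K^Q(\phi)=0$ for each $Q$, and hence $\mathcal K_0=0$.

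Let $\tau^\#(\xi,\eta)$ be the sum of $\widehat\tau$ over the orbit of $(\xi,\eta)$. We have shown that
$$\sum_{\xi,\eta}\xi^2\eta\,\tau^\#(\xi,\eta)\,e^{i(\xi,\eta)\cdot z}\int_0^1e^{i\xi vr}\phi(r)\,dr=0\qquad\text{for }\phi\in C_c^\infty(0,1).$$
Only finitely many orbits occur, and $\xi\eta$ is constant on each. The numbers $\xi$ form finitely many disjoint geometric progressions of ratio $\lambda$, so distinct ones satisfy $|\xi-\xi'|\ge c\max(|\xi|,|\xi'|)$. Take $\phi=\phi_0e^{-i\xi vr}$ with $\int\phi_0=1$, and let $|\xi|\to\infty$ along one orbit. The other frequencies contribute $O(1/|\xi|)$, so $\tau^\#$ vanishes on that orbit. Thus $\tau-\int\tau$ is a linear combination of differences $e\circ A^j-e$ of characters, and is a coboundary.
\end{proof}

We will use the hypothesis $\tau\in\U$ only through the following consequence.

\begin{lemma}\label{grid}
Let $\tau\in\U$. There is $\delta_0>0$ with the following property. Let $z\in\T$, $v\in[1,\lambda]$ and $i_1,i_2\ge1/\delta_0$, and let $U,S\subset[-\delta_0,\delta_0]$ be $\delta$-separated sets of $L$ points each. Then the oscillation of
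$$(u,s)\mapsto\sum_{i=-i_1}^{i_2}b\big(A^i(z+(u,s))\big)$$
on $\big(U\cup(v+U)\big)\times S$ is at least $\delta_0\delta^{2L}$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $\delta_0\to0$ and $(z,v)$ convergent. Choose $k,l$ as in \eqref{nonflat} for the limit, with $j=k+l<L$. Form the divided difference of order $j$ in $s$ at points of $S$, and of order $j+1$ in $u$ at $k+1$ points of $U$ and $l+1$ points of $v+U$. It is $O(\delta_0\delta^{2L-2j-1})$, so it tends to zero.

For $i\le0$, the $i$-th term of this divided difference is $O(\lambda^i)$. For $i>0$, note that the divided difference in $u$ is a bounded combination of divided differences within one cluster, of order at most $\max(k,l)\le j-1$. So the term is $O(\lambda^{-i})$. By the Hermite--Genocchi formula and dominated convergence, the limit is the left side of \eqref{nonflat} divided by $j!\,k!\,l!$. This is a contradiction.
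\end{proof}

\section{Factorization and extremal sets}\label{fact}
\subsection{Rectangles}
By a {\it rectangle} we mean $R=I\times J$, of area $|R|\le1$ and with lower left corner $(u_0,s_0)$, together with a frequency $t>0$. Subrectangles inherit the frequency. Let $T_R:L^2(J)\to L^2(I)$ have kernel $|R|^{-1/2}e^{it\Delta}$, and write $\mu_I(X)=|X\cap I|/|I|$. For $p\ge2$,
\begin{equation}\label{HS}
\|\one_XT_R\|\le\|\one_XT_R\|_p\le\|\one_XT_R\|_2=\mu_I(X)^{1/2}.
\end{equation}
Define
$$c(R)=\sum_{j:\ |J|\le\lambda^j\le1/|I|}b\big(A^j(u_0,s_0)\big),\qquad\cN(R)=t|R|\big(1+|c(R)|\big).$$
Replacing $R$ by $AR$ preserves these quantities and the singular values of $T_R$.

Given finite partitions $\cI$ of $I$ and $\cJ$ of $J$ into intervals, we write $x\in\cI$ and $y\in\cJ$ for the intervals and $\bar x,\bar y$ for their left endpoints. We set $\bar u=\bar x$ for $u\in x$, and $\bar s=\bar y$ for $s\in y$. Call the partitions {\it admissible} if, for some $M\ge2$, we have $|x|\le|I|/M$ and $\cN(I\times y)\le M/\log M$ for all $x,y$.

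\begin{lemma}\label{cells}
With $C$ depending only on $A$ and $\tau$:
\begin{enumerate}
\item $|c(R')-c(R)|\le C(1+\log(|R|/|R'|))$ whenever $R'\subset R$;
\item $\|\Box(u,u_0;s,s_0)-c(R)(u-u_0)(s-s_0)\|_V\le C|R|$ on $R$;
\item $\|t\,\Box(u,\bar u;s,\bar s)\|_V\le C$ on $R$, for admissible partitions.
\end{enumerate}
\end{lemma}
\begin{proof}
The $j$-th term of $c(R)$ changes by $O(\lambda^j|I|+\lambda^{-j}|J|)$ when the base point moves in $R$. This gives (1). For (2), linearize both factors of \eqref{box} for the indices $j$ which occur in $c(R)$. The error is $O(|R|(\lambda^j|I|+\lambda^{-j}|J|))$ for each, and the other indices contribute $O(|R|)$ in total.

For (3), the indices with $\lambda^j|I|>1$ contribute to $\|\Box\|_V$ at most
$$C\sum\min(1,\lambda^j|I|/M)\lambda^{-j}\max|y|\le C\frac{\log M}M|I|\max|y|.$$
For the other indices, replace the first factor of \eqref{box} by $i\lambda^j\xi e^{i\lambda^j\xi u_0}(u-\bar u)$. The total error is $O(|I|\max|y|/M)$. What remains is $(u-\bar u)g(s)$, where for $s\in y$
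$$g(s)=\sum_{\lambda^j|I|\le1}\int_{\bar y}^sb\big(A^j(u_0,s')\big)\,ds'=(s-\bar y)c(I\times y)+O(|y|).$$
Here we used that the $j$-th integral is $O(\lambda^j)$, because $b$ is a derivative in $s$. Altogether $\|t\Box\|_V\le C\frac{\log M}M\max_y\cN(I\times y)$.
\end{proof}

For admissible partitions, define $H:L^2(J)\to\ell^2(\cI\times\cJ)$ and $G:\ell^2(\cI\times\cJ)\to L^2(I)$ by
\begin{align*}
Hf(x,y)&=\Big(\frac{|x|}{|I||y|}\Big)^{1/2}\int_ye^{it(\Delta(\bar x,s)-\Delta(\bar x,\bar y))}f(s)\,ds,\\
Gg(u)&=\sum_y\Big(\frac{|y|}{|x||J|}\Big)^{1/2}e^{it\Delta(u,\bar y)}g(x,y)\qquad(u\in x).
\end{align*}
Then $H=\bigoplus_yH_y$ and $G=\bigoplus_xG_x$. The kernel of $GH$ is that of $T_R$ multiplied by $e^{-it\Box(u,\bar u;s,\bar s)}$. Identify $\ell^2(\cI)$ and $\ell^2(\cJ)$ isometrically with spaces of step functions. Then $H_y$ and $G_x$ are obtained from $T_{I\times y}$ and $T_{x\times J}$ by the same multiplier and by phases depending on one variable. By Lemma \ref{cells}(3),
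\begin{equation}\label{equiv}
\begin{gathered}
\|\one_XT_R\|_p\asymp\|\one_XGH\|_p,\qquad\|\one_\Omega H_y\|_p\asymp\|\one_\Omega T_{I\times y}\|_p,\\
\|\one_XG_x\one_Y\|_p\asymp\|\one_XT_{x\times J}\one_Y\|_p.
\end{gathered}
\end{equation}
Here $2\le p\le\infty$, $X$ is any measurable set, and $\Omega,Y$ are unions of intervals of $\cI,\cJ$. Let $\bar X$ denote the union of the intervals of $\cI$ which meet $X$. Then, with $C$ independent of the partitions,
\begin{equation}\label{peel}
\|\one_XT_R\|\le C\max_y\|\one_{\bar X}T_{I\times y}\|\,\max_x\|\one_XT_{x\times J}\|.
\end{equation}

We will iterate this as follows. Fix a large integer $D$, and suppose $\cN(R)>2^D$. Cut $I$ into $2^D$ equal parts, and let $\cJ$ consist of the maximal dyadic subintervals $y$ of $J$ with $\cN(I\times y)\le2^D/D$. These partitions are admissible, and $\cN(I\times y)\ge2^D/(CD)$ by Lemma \ref{cells}(1). Apply \eqref{peel}, and repeat with each $x\times J$. We call this {\it peeling}.

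\subsection{The extremal exponents}
Let $\Lambda(K)=\sup\{\|T_R\|:\cN(R)\ge K\}$ and
$$a=\liminf_{K\to\infty}\frac{-\log\Lambda(K)}{\log K}\ge0.$$
Theorem \ref{osc} follows if $a\ge\frac12$. {\it Until the end of \S\ref{entropy} we assume that $\tau\in\U$ and $\beta:=\frac12-a>0$.}

\begin{lemma}\label{smallc}
There are rectangles with $\cN=\cN(R)\to\infty$, $\|T_R\|=\cN^{-a+o(1)}$ and $|c(R)|\le(\log\cN)^2$.
\end{lemma}
\begin{proof}
The first two properties can be arranged by the definition of $a$. Suppose that $|c(R)|>(\log\cN)^2$ along a subsequence. By Lemma \ref{cells}(1), $c(R')\sim c(R)$ for all $R'\subset R$ of area at least $|R|/\cN$. We can therefore peel $D^{-1}\log_2\cN-O(1)$ times, and every rectangle $R'$ in a first factor of \eqref{peel} has $t|R'|\le1$ and $t|R'||c(R')|\asymp2^D/D$. Lemma \ref{cells}(2) and Plancherel's theorem give $\|T_{R'}\|\le C(2^D/D)^{-1/2}$. As $D$ is arbitrary, $\|T_R\|\le\cN^{-1/2+o(1)}$. This contradicts $a<\frac12$.
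\end{proof}

Fix $\zeta\in(0,1)$, to be chosen in \S\ref{entropy} in terms of $\beta$ and $L$ only, and put
$$p=\frac{40}{\beta\zeta},\qquad F(X,R)=\|\one_XT_R\|_p^p.$$
From now on, rectangles and sets depend on an integer $n\to\infty$, and we pass to subsequences freely. We write $f\lessapprox g$ for $f\le\lambda^{o(n)}g$, and $f\approx g$ if this holds both ways. An estimate proved for all sequences holds uniformly, since we may select a worst case for each $n$. A rectangle has {\it depth} $d>0$ if $t|R|\approx\lambda^{dn}$ and $|c(R)|\lessapprox1$. Any depth can be changed to $1$ by reindexing.

Let $\gamma$ be the largest number such that
\begin{equation}\label{gamma}
F(X,R)\lessapprox\lambda^{-\gamma dn}\mu_I(X)
\end{equation}
for all rectangles of depth $d$ and all $X\subset I$. Lemma \ref{smallc}, with $X=I$, gives $\gamma\le pa$. Call $(X,R)$ {\it extremal} if $|X|>0$ and \eqref{gamma} holds with $\approx$. Extremal pairs exist, by a diagonal argument.

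Let $h$ be the largest number such that some extremal pair has $\mu_I(X)\approx\lambda^{-hdn}$, and call such pairs {\it minimal}. The supremum is attained, again by a diagonal argument. By \eqref{HS} we have $h(\frac p2-1)\le\gamma\le pa$. Since $p\ge2/\beta$, this gives
\begin{equation}\label{hbound}
h\le1-\beta.
\end{equation}

\subsection{Submultiplicativity in Schatten norms}
Let $\cI,\cJ$ be admissible partitions with $\lambda^{O(n)}$ elements, let $X\subset I$, and put
$$\mathcal E=\max_{y,\Omega}\frac{F(\Omega,I\times y)}{\mu_I(\Omega)}\cdot\sum_x\mu_I(x)F(X,x\times J).$$
Here $\Omega$ runs over the nonempty unions of intervals of $\cI$ contained in $\bar X$.

\begin{lemma}\label{dyadic}
There are $O(n^6)$ quadruples $(\alpha,\sigma,Q,P)$, where $\alpha,\sigma>0$ and $Q=\bigoplus_xQ_x$, $P=\bigoplus_yP_y$ are nonzero orthogonal projections on $\ell^2(\cI\times\cJ)$, such that for every diagonal unitary $U$:
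\begin{enumerate}
\item $\|\one_XGUH\|_p^p\lessapprox e^{-n^2}+\max\,(\alpha\sigma)^p\|QUP\|_4^4$;
\item $\|QUP\|_4^4\le W:=\sum_{x,y}Q_x(y,y)P_y(x,x)$, and $(\alpha\sigma)^pW\le C\mathcal E$;
\item $\|\one_YQ_x\|\le2\alpha^{-1}\|G_x\one_Y\|$ and $\|\one_EP_y\|\le2\sigma^{-1}\|\one_EH_y\|$ for all $Y\subset\cJ$, $E\subset\cI$.
\end{enumerate}
In particular $F(X,R)\lessapprox\mathcal E+e^{-n^2}$.
\end{lemma}
\begin{proof}
Let $\alpha,\delta,\sigma$ run over the powers of $2$ between $e^{-n^2}$ and a large constant. Let $Q$ be the spectral projection of $(G^*\one_XG)^{1/2}$ for $(\alpha/2,\alpha]$. Let
$$\Omega=\{(x,y):\delta/2<Q_x(y,y)\le\delta\},$$
and let $P$ be the spectral projection of $(\one_\Omega HH^*\one_\Omega)^{1/2}$ for $(\sigma/2,\sigma]$. Item (3) follows from polar decomposition. Since $U$ commutes with $\one_\Omega$,
$$\one_XGUH=\sum_{\alpha,\delta,\sigma}(\one_XGQ)(QUP)(P\one_\Omega H)$$
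up to an error of Hilbert--Schmidt norm $\lambda^{O(n)}e^{-n^2/2}$. As $\|QUP\|\le1$ and $p\ge4$, we get (1).

The block structures of $Q$ and $P$ give $\|QUP\|_4^4\le\|QUP\|_2^2=W\le\delta\,\Tr P$. Let $\Omega_y\subset\cI$ and $\Omega^x\subset\cJ$ be the sections of $\Omega$, and note that $\Omega_y\subset\bar X$. By \eqref{equiv},
$$\sigma^p\,\Tr P_y\le CF(\Omega_y,I\times y),\qquad\alpha^p\delta\,\#\Omega^x\le2\alpha^p\,\Tr Q_x\le CF(X,x\times J).$$
Since $\sum_y\mu_I(\Omega_y)=\sum_x\mu_I(x)\#\Omega^x$, these inequalities prove (2).
\end{proof}

\begin{lemma}\label{hered}
Let $(X,R)$ be extremal of depth $d$, let $0<e<d$, and let the intervals of $\cI$ have length $\asymp\lambda^{-en}|I|$.
\begin{enumerate}
\item We have $\sum_x\mu_I(x)F(X,x\times J)\approx\lambda^{-\gamma(d-e)n}\mu_I(X)$.
\item Suppose that $(X,R)$ is minimal, and that the nonempty sets $X\cap x$ have the same measure up to $\approx$. Then $(X\cap x,x\times J)$ is minimal for some $x$, and $(\bar X,I\times y)$ is minimal of depth $e$ for some interval $y\subset J$.
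\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{cells}(1), we can cut $J$ into equal intervals so that the partitions are admissible and each $I\times y$ has depth $e$. Each $x\times J$ has depth $d-e$. By \eqref{gamma}, the two factors of $\mathcal E$ are $\lessapprox\lambda^{-\gamma en}$ and $\lessapprox\lambda^{-\gamma(d-e)n}\mu_I(X)$. Since $F(X,R)\lessapprox\mathcal E$, both bounds are attained. This proves (1), and provides extremal pairs $(\Omega,I\times y)$ and $(X\cap x,x\times J)$, with $\Omega\subset\bar X$.

Under the hypotheses of (2), the definition of $h$ gives
$$\mu_I(\bar X)\ge\mu_I(\Omega)\gtrapprox\lambda^{-hen},\qquad\mu_x(X)\gtrapprox\lambda^{-h(d-e)n}.$$
But $\mu_I(\bar X)\mu_x(X)\approx\mu_I(X)\approx\lambda^{-hdn}$, so all these inequalities hold with $\approx$. Finally, $F(\bar X,I\times y)\ge F(\Omega,I\times y)$.
\end{proof}

\section{A power saving via averaging over the twist}\label{twist}
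Throughout this section $m>0$ is fixed and $N=\lambda^{mn}$. Let $\hat u,\hat s\in[0,1]$ be the affine coordinates of a rectangle $R$. Let $T_R^\theta$ be obtained from $T_R$ by multiplying its kernel by $e^{i\theta\hat u\hat s}$.

\begin{prop}\label{gain}
There is $\eta>0$, independent of $m$, with the following property. Let $R$ have depth $2m$, let $\mu_I(X)\gtrapprox N^{-2}$, and let $\Theta$ be a set of integers of size $\lessapprox N$ in absolute value. Then
$$\sum_{\theta\in\Theta}\|\one_XT_R^\theta\|_p^p\lessapprox N^{-2\gamma}\mu_I(X)\big(N^{3\zeta}+N^{-\eta}\#\Theta\big).$$
\end{prop}

\subsection{Thin sets and flattening}
Let $M=2^{D\ell}$, with $D$ fixed and $\ell\to\infty$. We identify a subset $E$ of $M^{-1}\Z/\Z$ with a union of intervals of length $1/M$ in $[0,1)$, and so with a subset of $I$. Say that $E$ {\it branches at level} $i\in\{0,\dots,\ell-1\}$ if some dyadic interval of length $2^{-iD}$ contains two dyadic intervals of length $2^{-(i+1)D}$ which meet $E$. Call $E$ {\it thin} if it branches at no more than $(1-\zeta/2)\ell$ levels.

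\begin{lemma}\label{thin}
If $D$ is large enough and $t|R|\approx M\approx N$, then $\|\one_ET_R\|\lessapprox N^{-a-\beta\zeta/4}$ for every thin $E$.
\end{lemma}
\begin{proof}
Peel $\ell-o(\ell)$ times. For large $D$, each step contributes a factor at most
$$C\Lambda\big(2^D/(CD)\big)\le2^{-D(a-\beta\zeta/4)}.$$
At a level where $E$ does not branch, \eqref{HS} improves this to $C2^{-D/2}\le2^{-D(a+\beta-\beta\zeta/4)}$. There are at least $\zeta\ell/2-o(\ell)$ such steps.
\end{proof}

We need the following part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Sh}. Here $\|\nu\|_2^2=\sum_x\nu(x)^2$.

\smallskip
{\it Given $\epsilon>0$ and $D_0$, there are $D\ge D_0$ and $\epsilon'>0$ such that the following holds for large $\ell$. If probability measures $\nu',\nu$ on $M^{-1}\Z/\Z$ satisfy $\|\nu'*\nu\|_2\ge M^{-\epsilon'}\|\nu'\|_2$, then a translate of $\nu$ gives mass at least $M^{-\epsilon}$ to a set which branches at no more than $D^{-1}\log_2\|\nu'\|_2^{-2}+\epsilon\ell$ levels.}

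\smallskip
Take $\epsilon=\beta\zeta/8$, with $D_0$ given by Lemma \ref{thin}. This fixes $D$ and $\epsilon'$. Put $k=\lceil1/\epsilon'\rceil+1$. We claim that if $\nu$ gives mass less than $M^{-\beta\zeta/8}$ to every translate of a thin set, then
\begin{equation}\label{flatten}
\|\nu^{*k}\|_2^2\le M^{\zeta-1}.
\end{equation}
Indeed, the norms $\|\nu^{*j}\|_2$ are nonincreasing and lie in $[M^{-1/2},1]$. So the theorem applies to $\nu'=\nu^{*j}$ for some $1\le j<k$. If \eqref{flatten} failed, the set it produces would be thin.

\subsection{Proof of Proposition \ref{gain}}
Put $\eta=\beta\zeta/(2k)$. Choose $M=2^{D\ell}\approx N$ so that $M\ge\max_\Theta|\theta|$ and the partitions of $I$ and $J$ into $M$ equal parts are admissible. Label their intervals by $x,y\in M^{-1}\Z\cap[0,1)$. Since $\|\theta(\hat u\hat s-xy)\|_V\le2$, we have
$$\|\one_XT_R^\theta\|_p\asymp\|\one_XGU_\theta H\|_p,\qquad U_\theta=\mathrm{diag}(e^{i\theta xy}).$$
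The rectangles $I\times y$ and $x\times J$ have depth $m$, so $\mathcal E\lessapprox N^{-2\gamma}\mu_I(X)$. By Lemma \ref{dyadic}, every term of the sum is $\lessapprox N^{-2\gamma}\mu_I(X)$. It is then enough to fix one quadruple and show that
$$\Theta'=\big\{\theta\in\Theta:(\alpha\sigma)^p\|QU_\theta P\|_4^4\ge N^{-2\gamma-\eta}\mu_I(X)\big\}$$
has $\lessapprox N^{3\zeta}$ elements. Assume that it is nonempty. By Lemma \ref{dyadic}(2),
\begin{equation}\label{large}
\|QU_\theta P\|_4^4\gtrapprox N^{-\eta}W\qquad(\theta\in\Theta').
\end{equation}
Since $W\le M^2$ and $\gamma\le pa$, we also have $(\alpha\sigma)^p\gtrapprox N^{-2pa-5}$. On the other hand $\alpha,\sigma\lessapprox N^{-a}$, by Lemma \ref{dyadic}(3). Hence
$$\alpha,\sigma\gtrapprox N^{-a-5/p}=N^{-a-\beta\zeta/8}.$$

These lower bounds force the columns of $Q_x$ and $P_y$ to be spread out. If $Y\subset\cJ$ is an interval of relative length $\asymp N^{-\zeta}$, then
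$$\|G_x\one_Y\|\asymp N^{-\zeta/2}\|T_{x\times Y}\|\lessapprox N^{-\zeta/2-a(1-\zeta)}=N^{-a-\beta\zeta}.$$
So Lemma \ref{dyadic}(3) gives
\begin{equation}\label{near}
\sum_{y':\,|y'-y|\le N^{-\zeta}}|Q_x(y,y')|^2\lessapprox N^{-\beta\zeta}Q_x(y,y).
\end{equation}
Next, when $P_y(x,x)\ne0$, consider the probability measure $\nu_{x,y}(x')=|P_y(x',x)|^2/P_y(x,x)$. A translate modulo $1$ of a thin set is covered by two thin subsets of translates of $I$. By Lemmas \ref{dyadic}(3) and \ref{thin}, its $\nu_{x,y}$-measure is $\lessapprox N^{-\beta\zeta/4}$. Thus $\nu_{x,y}$ satisfies \eqref{flatten}.

We now expand the fourth moment. With $g=Q_x(y,y')P_y(x',x)$ and $g'=Q_{x'}(y',y)P_{y'}(x,x')$,
$$\|QU_\theta P\|_4^4=\Tr\big[(QU_\theta PU_\theta^*)^2\big]=\sum_{x,x',y,y'}gg'\,e^{i\theta(x-x')(y'-y)}.$$
Exchanging $(x,y)$ and $(x',y')$ exchanges $g$ and $g'$ and preserves the phase. We may therefore replace each nonzero $gg'$ by $w=2gg'|g|^2/(|g|^2+|g'|^2)$, which satisfies $|w|\le|g|^2$. Summing first over $x'$, we get
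\begin{equation}\label{fourth}
\|QU_\theta P\|_4^4\le\sum_{x,y,y'}|Q_x(y,y')|^2P_y(x,x)\,\big|\phi_{x,y,y'}\big(\theta(y'-y)\big)\big|.
\end{equation}
Here $\phi_{x,y,y'}$ is the Fourier transform of a complex measure on $M^{-1}\Z\cap[0,1)$ which is independent of $\theta$ and dominated by $\nu_{x,y}$. The weights in \eqref{fourth} sum to $W$.

By \eqref{near}, the terms with $|y'-y|\le N^{-\zeta}$ contribute $\lessapprox N^{-\beta\zeta}W$. For any other term, write $\phi(\xi)^k=\sum_{j=0}^{kM}a_je^{-ij\xi/M}$. Then $\sum|a_j|^2\le M^{\zeta-1}$ by \eqref{flatten}. The points $\theta(y'-y)/M$ lie in $[-1,1]$ and are $N^{-\zeta}/M$-separated. The large sieve inequality gives
$$\sum_{\theta\in\Theta'}\big|\phi\big(\theta(y'-y)\big)\big|^{2k}\le C(kM+MN^\zeta)\sum_j|a_j|^2\lessapprox N^{2\zeta}.$$
Average \eqref{fourth} over $\Theta'$, and use \eqref{large} and H\"older's inequality:
$$N^{-\eta}\lessapprox N^{-\beta\zeta}+\big(N^{2\zeta}/\#\Theta'\big)^{1/(2k)}.$$
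Hence $\#\Theta'\lessapprox N^{2\zeta+2k\eta}\le N^{3\zeta}$. \qed

\section{Entropy of Birkhoff sums and proof of Theorem \ref{osc}}\label{entropy}
We now fix the constants, in this order. Let $\ell_0>21L^3/\beta$ be an integer, and let $K\ge100L\ell_0$ be a power of $2$. Put $\kappa=1/K$ and $\zeta=\kappa/6$. This determines $p$, $\gamma$, $h$ and $\eta$. Finally choose $0<\epsilon<\min(\eta,\kappa/2)$ and an integer $i_0\ge K/\epsilon$.

\subsection{A uniform minimal set}
Consider a bounded number of maps on a set $X$, each with $\lambda^{O(n)}$ values. Call $X$ {\it uniform} if, for each map, the nonempty fibres have the same measure up to $\approx$. We claim that every minimal pair has a uniform minimal subpair. The argument is a standard regularization, as in \cite{ANSTV}.

Let $Y\subset X$ have $\mu_I(Y)\ge e^{-n^2}$. Discard the fibres of measure less than $e^{-2n^2}$ and apply the pigeonhole principle. We find numbers $m_i$ and a set $Y_1\subset Y$ with $\mu_I(Y_1)\ge n^{-C}\mu_I(Y)$, such that the fibre in $Y$ of the $i$-th map through any point of $Y_1$ has measure in $[m_i,2m_i)$. There are at most $\mu_I(Y)/m_i$ such fibres. Now repeatedly delete from $Y_1$ any fibre whose remaining measure is below $n^{-C-1}m_i$. At least half of $Y_1$ survives, and it is uniform. Repeating this on the complement, we split $X$ into $n^{O(1)}$ uniform sets and a remainder of measure at most $e^{-n^2}$. By the triangle inequality and \eqref{HS}, one of these sets $X'$ has $F(X',R)\approx F(X,R)$. It is minimal, which proves the claim.

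Apply this, and then Lemma \ref{hered}(2) with $d=1$ and $e=5/6$. After reindexing we obtain a minimal pair of depth $1$ with $|R|\le C\lambda^{-5n}$. Fix $(\omega,\omega^*)\in\Gamma$ with $\omega>0$. Applying a power of $A$ and enlarging $I$ by a bounded factor, we arrive at a minimal pair $(X,R)$ of depth $1$ with
$$I=[u_0,u_0+\omega),\qquad|J|\le\lambda^{-4n}.$$

\subsection{Digits}
Write each $u\in I$ as $u_0+\omega\sum_{i\ge1}d_i\lambda^{-i}$, using the greedy expansion in base $\lambda$; compare \cite{SV}. Suppose that $v=\omega\sum_{k_1<i\le k_2}e_i\lambda^{-i}\ne0$, with bounded integers $e_i$, and put $v^*=\omega^*\sum e_i\lambda^i$. Then $(v,v^*)\in\Gamma$, so \eqref{norm} gives
\begin{equation}\label{sep}
c\lambda^{-k_2}\le|v|\le C\lambda^{-k_1},\qquad c\lambda^{k_1}\le|v^*|\le C\lambda^{k_2}.
\end{equation}
In particular, the points with a given word $x$ of first $k$ digits form an interval of length $\asymp\lambda^{-k}$. We identify it with $x$. Its left endpoint is $\bar x=u_0+\omega\sum_{i\le k}d_i\lambda^{-i}$. We use the same formula for words which do not occur in greedy expansions, and define
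$$B(x)=\sum_{j=-2n}^{k-1}b\big(A^j(\bar x,s_0)\big).$$

\begin{lemma}\label{compare}
Let $x,x'$ be words of length $k_2\le n$ which agree after position $k_1$.
\begin{enumerate}
\item For any word $w$, $\ B(xw)-B(x'w)=B(x)-B(x')+O(n\lambda^{k_1-k_2})$.
\item For any interval $y\subset J$, the function
$$\Box(\bar x+u,\bar x;s,\bar y)-\Box(\bar x'+u,\bar x';s,\bar y)-\big(B(x)-B(x')\big)u(s-\bar y)$$
has $V$-norm $O(\lambda^{(k_1-k_2)/2}\lambda^{-k_2}|y|)$ on $[0,2\omega\lambda^{-k_2}]\times y$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\delta_j:=\dist\big(A^j(\bar x-\bar x',0),\Gamma\big)\le C\min(\lambda^j,\lambda^{k_1-j})$. In (1), an index $j<k_2$ contributes a second difference of size $O(\lambda^{j-k_2}\delta_j)$, and an index $j\ge k_2$ contributes $O(\delta_j)$.

For (2), write the $j$-th term of $\Box(\bar x+u,\bar x;s,\bar y)$ as $u(s-\bar y)\psi_j^x$. From \eqref{box},
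$$\|\psi_j^x-b(A^j(\bar x,s_0))\|_V\le C(\lambda^{j-k_2}+\lambda^{-j}|J|),\qquad\|\psi_j^x-\psi_j^{x'}\|_V\le C\delta_j.$$
Use the first bound for $-2n\le j<(k_1+k_2)/2$. For the other $j$ use the second, noting that the corresponding terms of $B(x)-B(x')$ are also $O(\delta_j)$.
\end{proof}

Positions will now be measured in units of $n$, which we may take divisible by $K^{i_0+1}$. For $k,l,r\in K^{-i_0-1}\Z\cap[0,\frac12]$, consider the following maps on $X$:
$$\sD_{k,l}=(d_i)_{kn<i\le ln},\qquad\sB_{k,r}=\lfloor\lambda^{rn}B(\sD_{0,k})\rfloor,\qquad\sS_{k,r}=(\sD_{k-r,k},\sB_{k,r}).$$
A negative position is read as $0$. We may assume that $X$ is uniform for all tuples $\pi$ of these maps. Let $\#\pi$ be the number of values of $\pi$, and put
$$\sH(\pi)=\lim\frac1n\log_\lambda\#\pi.$$
By uniformity, $\sH(\pi)$ is the limit of the normalized Shannon entropy of $\pi$ for a random point of $X$. So it obeys the usual entropy inequalities. We say that $\pi$ {\it determines} $\pi'$ if $\sH(\pi'|\pi)=0$.

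Lemma \ref{hered}(2) gives $\sH(\sD_{0,k})=(1-h)k$. With \eqref{hbound}, we get
\begin{equation}\label{rates}
\beta(l-k)\le\sH(\sD_{k,l})\le l-k,\qquad\sH(\sB_{k,r})\le r.
\end{equation}
By Lemma \ref{compare}(1), $(\sS_{k,r},\sD_{k,l})$ determines $\sS_{l,r'}$ for all $r'\le r$.

\subsection{Choice of a scale}
The next statement finds a scale at which the fine digits of the Birkhoff sum carry information, but say almost nothing about the digits of $u$ that follow.

\begin{prop}\label{scale}
There are $k,m>0$ with $5m\le k$ and $k+2m\le\frac12$ such that
$$\Xi=(\sD_{k-5m,k},\sB_{k,m}),\qquad\Sigma=(\Xi,\sB_{k,2m}),\qquad\sW=\sD_{k,k+2m}$$
satisfy $\sH(\sW|\Xi)-\sH(\sW|\Sigma)\le\epsilon m$ and $\sH(\Sigma|\Xi)\ge\kappa m$.
\end{prop}
\begin{proof}
{\it Step 1: a block with short memory.} For $r=K^{-i}$ put
$$f_i=\sum_{k\in r\Z\cap[0,1/2)}\sH(\sD_{k,k+r}|\sS_{k,r})\in[0,\tfrac12].$$
Choose $1\le i\le i_0$ with $f_{i+1}-f_i\le1/(2i_0)$, and set $r=K^{-i}$, $\varrho=r/K$. For $k_0\in r\Z\cap[0,\frac12)$ and $k\in\varrho\Z\cap[k_0,k_0+r)$, put $\sZ_k=(\sS_{k_0,r},\sD_{k_0,k})$. By the chain rule,
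$$f_{i+1}-f_i=\sum_{k_0}\sum_k\big[\sH(\sD_{k,k+\varrho}|\sS_{k,\varrho})-\sH(\sD_{k,k+\varrho}|\sZ_k)\big].$$
Every bracket is nonnegative, because $\sZ_k$ determines $\sS_{k,\varrho}$. Fix $k_0$ for which the inner sum is at most $r/i_0\le\epsilon\varrho$. For $k<l$ in $\varrho\Z\cap[k_0,k_0+r]$ we obtain
\begin{equation}\label{memory}
\sH(\sD_{k,l}|\sS_{k,\varrho})\le\sum_{k'\in\varrho\Z\cap[k,l)}\sH(\sD_{k',k'+\varrho}|\sS_{k',\varrho})\le\sH(\sD_{k,l}|\sZ_k)+\epsilon\varrho.
\end{equation}
Since $\sH(\sS_{k,\varrho})\le2\varrho$, it follows that
\begin{equation}\label{indep}
\sH(\sD_{k,l}|\sZ_k)\ge\sH(\sD_{k,l})-3\varrho.
\end{equation}

Take $k=k_0+r/2$ and $m\in\{\varrho,2\varrho,4\varrho,\dots,r/32\}$. Then $\Xi$ determines $\sS_{k,\varrho}$, and $\sZ_k$ determines $\Sigma$. So \eqref{memory} gives the first inequality of the proposition for all these $m$. Suppose that the second fails for all of them. The chain rule then gives
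\begin{equation}\label{rigid}
\sH(\sB_{k,r/16}|\sD_{k-r/4,k})\le\varrho+\kappa r/16\le2\varrho.
\end{equation}

{\it Step 2: a grid on which $B$ is almost constant.} Put $\ell=\ell_0\varrho$. Split $\sD_{k_0,k}$ into consecutive words $V_1,\dots,V_6$, the first five of length $\ell n$. Then $V_6$ contains $\sD_{k-r/4,k}$. Using \eqref{indep} six times, and then \eqref{rigid}, we get
$$\sH\big(V_1,V_3,V_5\,\big|\,\sS_{k_0,r},V_2,V_4,V_6,\sB_{k,r/16}\big)\ge\sH(V_1)+\sH(V_3)+\sH(V_5)-20\varrho.$$
So on some fibre of the conditioning map, the values of $(V_1,V_3,V_5)$ form a set $\mathcal S$ of density at least $\lambda^{-21\varrho n}$ in the product of the three ranges.

Choose $L$ words independently and uniformly in each range. By H\"older's inequality, applied three times, all $L^3$ triples lie in $\mathcal S$ with probability at least $\lambda^{-21L^3\varrho n}$. By \eqref{rates}, a repetition occurs with probability $\lessapprox\lambda^{-\beta\ell n}$, which is smaller. Hence $\mathcal S$ contains a product of three sets of $L$ distinct words.

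The corresponding $L^3$ words of length $kn$ share $\sS_{k_0,r}$ and $\sB_{k,r/16}$. Replace their first $k_0n$ digits by those of one of them. By Lemma \ref{compare}(1), this changes $B$ by $O(n\lambda^{-rn})$. We now have $L^3$ words which differ only in $V_1,V_3,V_5$, and on which $B$ is constant up to $O(\lambda^{-rn/16})$.

{\it Step 3: the contradiction.} Keep two of the choices for $V_3$. The left endpoints of our words are then $u_*+v_1+v_3+v_5$, where $v_1$ and $v_5$ each take $L$ distinct values including $0$, and $v_3\in\{0,\lambda^{-j_0}v\}$ with $v\in[1,\lambda]$. By \eqref{sep}, $j_0$ lies within $O(1)$ of $[(k_0+2\ell)n,(k_0+3\ell)n]$. With $z=A^{j_0}(u_*,s_0)$,
$$A^{j_0}(u_*+v_1+v_3+v_5,s_0)\equiv z+\big(\lambda^{j_0}v_3+\lambda^{j_0}v_5,\ -\lambda^{-j_0}v_1^*\big)\pmod\Gamma.$$
By \eqref{sep} again, the sets $U=\{\lambda^{j_0}v_5\}$ and $S=\{-\lambda^{-j_0}v_1^*\}$ lie within $C\lambda^{-\ell n}$ of $0$ and are $c\lambda^{-3\ell n}$-separated. Lemma \ref{grid} says that $B$ oscillates by at least $c\lambda^{-6L\ell n}$ on these words. This is impossible, because $r/16>6L\ell$.
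\end{proof}

\subsection{End of the proof of Theorem \ref{osc}}
Take $k,m$ from Proposition \ref{scale}, and put $l=k+2m$ and $N=\lambda^{mn}$. Let $X'$ be the union of the intervals given by the values of $\sD_{0,l}$. By Lemma \ref{hered}(2), $(X',I\times y)$ is minimal of depth $l$ for some $y\subset J$. Apply Lemma \ref{hered}(1) to this pair, with $e=k$. With $x$ running over the values of $\sD_{0,k}$, we get
\begin{equation}\label{below}
\sum_xF(X',x\times y)\approx N^{-2\gamma-2}\,\#\sD_{0,l}.
\end{equation}
We will bound the same sum from above.

Fix a value $\xi$ of $\Xi$ and a word $x_\xi$ with this value. Let $I_\xi=[\bar x_\xi,\bar x_\xi+2\omega\lambda^{-kn})$. The rectangle $R_\xi=I_\xi\times y$ has depth $2m$. For each $x$ with $\Xi(x)=\xi$, translate $X'\cap x$ by $\bar x_\xi-\bar x$ to a set $X_x\subset I_\xi$, and put
$$\theta(x)=\big\lfloor t|R_\xi|\big(B(x)-B(x_\xi)\big)\big\rfloor.$$
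Then $|\theta(x)|\lessapprox N$, since $x$ and $x_\xi$ share $\sB_{k,m}$. They also share their last $5mn$ digits, so the error in Lemma \ref{compare}(2), multiplied by $t$, is $\lessapprox N^{-1/2}$. Hence
$$F(X',x\times y)\le C\|\one_{X_x}T_{R_\xi}^{\theta(x)}\|_p^p.$$

Let $X_\xi$ be the union of these sets $X_x$, and let $\Theta_\xi$ be the set of values $\theta(x)$. Since $t|R_\xi|\approx N^2$, each value of $\theta$ corresponds to $\lessapprox1$ values of $\Sigma$, and conversely. Uniformity therefore gives
$$\#\Theta_\xi\lessapprox\frac{\#\Sigma}{\#\Xi},\qquad N^{-2}\lessapprox\mu_{I_\xi}(X_\xi)\lessapprox N^{-2}\frac{\#(\Xi,\sW)}{\#\Xi}.$$
It also shows that, for fixed $\theta$, each point belongs to $\lessapprox\#\sD_{0,l}/\#(\Sigma,\sW)$ of the sets $X_x$ with $\theta(x)=\theta$.

Put $S=\one_{X_\xi}T_{R_\xi}^\theta$. Jensen's inequality for the trace gives $\|\one_{X_x}S\|_p^p\le\Tr\big(\one_{X_x}(SS^*)^{p/2}\big)$. Therefore
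$$\sum_{x:\ \Xi(x)=\xi,\ \theta(x)=\theta}F(X',x\times y)\lessapprox\frac{\#\sD_{0,l}}{\#(\Sigma,\sW)}\,\|\one_{X_\xi}T_{R_\xi}^\theta\|_p^p.$$
Sum over $\theta\in\Theta_\xi$ by Proposition \ref{gain}, and then over $\xi$:
\begin{align*}
\sum_xF(X',x\times y)&\lessapprox N^{-2\gamma-2}\,\#\sD_{0,l}\;\frac{\#(\Xi,\sW)/\#\Xi}{\#(\Sigma,\sW)/\#\Sigma}\,\Big(N^{\kappa/2}\frac{\#\Xi}{\#\Sigma}+N^{-\eta}\Big)\\
&\lessapprox N^{-2\gamma-2}\,\#\sD_{0,l}\;N^\epsilon\big(N^{-\kappa/2}+N^{-\eta}\big).
\end{align*}
The last step is Proposition \ref{scale}. As $\epsilon<\min(\eta,\kappa/2)$, this contradicts \eqref{below}. Hence $a\ge\frac12$, and Theorem \ref{osc} is proved. \qed

\section{The lower bound via random perturbations}\label{lower}
It remains to show that $\rho_\infty\ge\lambda^{-1/2}$ on a residual set. Like \cite{Naud}, we use a second moment over random $\tau$, but we must keep $\tau$ near a given function while $q\to\infty$.

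For fixed $k$ and rational $\rho<\lambda^{-1/2}$, the set of $\tau$ satisfying \eqref{rhodef} is closed. We show that it has empty interior. Suppose that it contains all smooth functions in a $C^r$-ball around $\tau$, with $r\ge1$. Let $q\to\infty$, and put $n=\lceil K_1\log q\rceil$, where $K_1$ is a large constant, and $\delta=q^{-1/(4r)}$.

Choose bump functions $\chi_i\ge0$ with bounded overlap, with supports of diameter at most $\delta$, and with $\|\chi_i\|_{C^r}\le C\delta^{-r}$, such that at each point some $\chi_i$ equals $1$. Let $X_i$ be independent random variables with a fixed smooth density supported in $[-1,1]$. Put
$$W=q^{1/2}\sum_iX_i\chi_i,\qquad e_x=e^{iW^{(n)}(x)}.$$
For large $q$, the function $\tau+W/(2\pi q)$ always lies in the ball.

Call $x\in\T$ {\it good} if $x,Ax,\dots,A^nx$ are at mutual distances greater than $(\|A\|+2)\delta$. Since $A^j-A^{j'}$ preserves Lebesgue measure for $j\ne j'$, the other points have measure $O(n^2\delta^2)=o(1)$. Say that $x'$ {\it shadows} $x$ if $d(A^jx,A^jx')\le\delta$ for $0\le j<n$. In that case $x'=x+(u,s)$ with $|u|\le C\delta\lambda^{-n}$ and $|s|\le C\delta$. We claim that
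\begin{equation}\label{orth}
\E(e_{x'}\overline{e_x})=O(q^{-\infty})\quad\text{if $x$ is good and $x'$ does not shadow $x$.}
\end{equation}
Suppose first that some $A^jx$, $j<n$, is farther than $\delta$ from all $A^{j'}x'$, $j'<n$. Then $\chi_i^{(n)}(x)-\chi_i^{(n)}(x')\ge1$ for some $i$, and integrating over $X_i$ gives \eqref{orth}. Otherwise there is a map $\pi$ of $\{0,\dots,n-1\}$ to itself with $d(A^jx,A^{\pi(j)}x')\le\delta$. Goodness forces $\pi$ to be a bijection, and forces $j'=j+1$ whenever $\pi(j')=\pi(j)+1$. So $\pi$ is the identity and $x'$ shadows $x$. This proves the claim.

There are two squares $S_1,S_2$ of side $q^{-2}$ such that the set $\mathcal G$ of good points in $S_1\cap A^{-n}S_2$ has measure at least $q^{-8}/2$. Take $g,f$ with values in $[0,1]$, equal to $1$ on the $q^{-2}$-neighbourhoods of $S_1,S_2$ respectively, with supports of diameter $O(q^{-2})$ and $C^k$ norms $O(q^{2k})$. By \eqref{rhodef},
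$$Z=\int e^{2\pi iq\tau^{(n)}(x')}e_{x'}\,f(A^nx')g(x')\,dx'\qquad\text{satisfies}\qquad|Z|\le Cq^{5k}\rho^n.$$

Let $x\in\mathcal G$. By \eqref{orth}, only points shadowing $x$ matter in $\E(Z\overline{e_x})$. Those in the support of the integrand have $|u|\le Cq^{-2}\lambda^{-n}$ and $|s|\le Cq^{-2}$, so the total phase is constant on them up to $O(1/q)$. Hence $|\E(Z\overline{e_x})|\ge cq^{-4}\lambda^{-n}$.

The set $\mathcal G$ contains $\lceil cq^{-8}\lambda^n\rceil$ points, none of which shadows another. Their number is polynomial in $q$, so by \eqref{orth} the Gram matrix of the corresponding $e_x$ has norm at most $2$. Bessel's inequality gives $\E|Z|^2\ge cq^{-16}\lambda^{-n}$. Thus $(\lambda\rho^2)^{-n}\le Cq^{10k+16}$, which is false if $K_1$ is large. The proof of Theorem \ref{main} is complete. \qed

\bigskip
We end with two questions. Does $\U$ contain every real analytic function which is not cohomologous to a constant? The Vandermonde argument of \S\ref{flat} then becomes a moment problem, and we do not know that it is determinate. Second, is $\rho_\infty(\tau)=\lambda^{-1/2}$ for every $\tau\in\U$? By Theorem \ref{main}, only the lower bound is missing.

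\end{document}
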